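\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assm}[thm]{Assumption}
\newtheorem{lem}{Lemma}
\renewcommand{\thelem}{A.\arabic{lem}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\uq}{\underline{q}}
\newcommand{\stu}{\mathrm{stu}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\stab}{\mathrm{stab}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Exact Likelihood and Efficient Estimation of\\ Preferences from One Stable Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the preferences of both sides can be estimated from one finite market of many-to-one matching without transfers. We derive the exact likelihood of the deferred acceptance outcome, for any numbers of students, colleges, and seats, and with arbitrary dependence among each student's tastes and scores. It is an integral over cutoffs of the product of individual match probabilities times a determinant. In regular, identified parametric models with $n$ students, we use it to prove local asymptotic normality, to find the efficiency bound, and to show that the posterior attains the bound with correct coverage. Capacities need only be large relative to $\log n$, so the number of colleges can be almost proportional to $n$. The Bayesian procedure used in practice, which conditions on stability alone, attains the same bound under any selection of a stable matching if capacities are large relative to $\sqrt n\log n$. It can fail when they are of order $\sqrt n$.
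\end{abstract}

\section{Introduction}

Students are assigned to colleges, children to schools, and doctors to hospitals in markets where both sides choose and prices do not clear the market. The researcher often sees only the final assignment, and sees it once. He, Sinha, and Sun (2024), henceforth HSS, ask whether such data identify the preferences of both sides, and how those preferences can be estimated.

HSS answer the first question for a continuum of students and a fixed number of colleges. For the second, they adopt a parametric Bayesian procedure that conditions on the stability of the observed matching, and they support it by simulation. To our knowledge, it has not been known whether this procedure is consistent, whether its credible sets are confidence sets, or what precision the best estimator can reach. This paper answers these questions in the finite market itself.

There are three obstacles. First, students compete for seats, so their matches are dependent. Second, a finite market can have several stable matchings, so the probability that the observed matching is stable is not a likelihood: summed over matchings, it exceeds one by an amount that depends on the parameter. Third, every full college has its own unobserved admission cutoff, and colleges are numerous. The application in HSS has $n=9{,}304$ students and $125$ schools, more than $\sqrt n$. In nonlinear panel models, this many incidental parameters typically cause a bias of the same order as the standard error (Hahn and Newey, 2004).

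Our starting point is an identity (Theorem~\ref{thm:exact}). For every matching $\mu$,
\[
\PP(\text{deferred acceptance yields }\mu)
=\int \prod_{i=1}^n \PP\big(i\text{ chooses }\mu(i)\text{ at cutoffs }\delta\big)\,\det K(\delta)\,d\delta .
\]
The product is the likelihood of independent students who face given cutoffs. The matrix $K$ has one row per full college and is a sample analogue of the Jacobian of demand. The identity involves no approximation and no parametric assumption. If $K$ is replaced by its diagonal, the same integral gives the probability that $\mu$ is stable.

Our main result (Theorem~\ref{thm:main}) is that the exact likelihood delivers efficient inference in regular parametric models whenever the smallest capacity is large relative to $\log n$. The efficiency bound equals that of an independent sample of discrete choices with unknown cutoffs. The posterior mean attains it, and credible sets have correct coverage. There is no first-order incidental parameter bias, even with $n^{0.99}$ colleges.

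We then turn to decentralized markets, where the researcher does not know which stable matching was selected. The procedure of HSS is valid and attains the same bound under every selection rule if capacities are large relative to $\sqrt n\log n$ (Theorem~\ref{thm:stab}). This condition is sharp up to the logarithm: with capacities of order $\sqrt n$, coverage can be arbitrarily close to zero (Proposition~\ref{prop:fail}).

The idea behind the main result is as follows. With many colleges, a Laplace approximation of the integral is too crude to locate the maximum of the likelihood. It is much easier to approximate the likelihood's \emph{curvature}. A likelihood that is nearly Gaussian in shape, and that sums to one at every parameter value, must have a centered Gaussian score. The determinant supplies this normalization.

\paragraph{Related Literature.}
HSS and Agarwal and Somaini (2022) establish identification from excluded shifters on both sides. We take identification as given. Table~\ref{tab:lit} lists the closest results on estimation.

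\begin{table}[h]
\centering\footnotesize
\caption{Estimation in Matching Markets without Transfers}\label{tab:lit}
\begin{tabular}{p{0.31\textwidth}p{0.31\textwidth}p{0.29\textwidth}}
\toprule
Study & Setting & Result\\
\midrule
Agarwal and Somaini (2018); Fack et al.\ (2019) & Observed priorities, fixed number of schools & Large-market estimation of student preferences\\[2pt]
Menzel (2015) & One-to-one, sample from a limit market & Limit likelihood for the joint surplus\\[2pt]
Diamond and Agarwal (2017) & Homogeneous preferences on both sides & Asymptotics for minimum distance\\[2pt]
Kim et al.\ (2019); Schwartz and Song (2021) & Identical or nearly identical college rankings & Monte Carlo tests; laws of large numbers\\[2pt]
S{\o}rensen (2007); Logan et al.\ (2008); HSS & Latent preferences on both sides & Bayesian computation\\[2pt]
This paper & Latent, heterogeneous preferences on both sides; many colleges & Exact likelihood, efficiency, and coverage\\
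\bottomrule
\end{tabular}
\end{table}

Integral formulas for the probability of stability begin with Knuth (1976) and Pittel (1989), for one-to-one markets with uniform preferences. Ashlagi et al.\ (2023) use a logit version. The closest antecedent of Theorem~\ref{thm:exact} is Mauras (2020). Following Mertens (2015), he computes the probability that a one-to-one matching is optimal for one side by inclusion--exclusion over rotations, for a special family of preference distributions. We use the same device, together with the cycle criteria of Irving and Leather (1986) and Erdil and Ergin (2008). What we add is that, with cutoffs as the variables of integration, the sum is a single determinant, for arbitrary capacities and distributions.

Our proofs also use the cutoff analysis of Azevedo and Leshno (2016), the normalization argument of Sweeting (1980), and the least favorable change of variables familiar from semiparametric Bernstein--von Mises theorems (Bickel and Kleijn, 2012). The determinant plays a role similar to the bias-reducing priors of Arellano and Bonhomme (2009), except that here it is implied by the model.

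Section~\ref{sec:model} sets up the model, Section~\ref{sec:lik} derives the likelihood, Section~\ref{sec:est} studies estimation, and Section~\ref{sec:conc} concludes. Proofs are in the Appendix.

\section{Model}\label{sec:model}

There are $n$ students and a set $\bC=\{1,\dots,C\}$ of colleges. The outside option is $0$. College $c$ has $q_c\ge1$ seats, responsive preferences, and an acceptability threshold $T_c\in\mathbb R$. Student $i$ obtains utility $u_{ic}$ from option $c$. College $c$ values her at $v_{ci}$, which we call her \emph{score}. Her \emph{type} is the list of all her utilities and scores. Probabilities are conditional on covariates, so students need not be identically distributed.

\begin{assm}\label{a:basic}
Types are independent across students. For each $i$, the utilities $u_{i0},\dots,u_{iC}$ are almost surely distinct, and each score $v_{ci}$ has a Lebesgue density.
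\end{assm}

Dependence within a type is unrestricted, and no separability is imposed.

\subsection{Stable Matchings and Cutoffs}

A matching $\mu$ assigns each student an option, with at most $q_c$ students at college $c$. The \emph{waitlist} of $c$ consists of the students with $u_{ic}>u_{i\mu(i)}$ and $v_{ci}\ge T_c$. Its \emph{head} is the member with the highest score. A matching is \emph{stable} if all matches are acceptable to both parties, colleges with vacancies have empty waitlists, and every full college ranks its entire class above its waitlist.

We use two classical facts (Gale and Shapley, 1962; Roth and Sotomayor, 1990, Chapter 5). First, student-proposing deferred acceptance yields the stable matching that is best for every student, and college-proposing deferred acceptance yields the one that is worst for every student. These are called \emph{student-optimal} and \emph{college-optimal}. Second, each college has the same enrollment in all stable matchings.

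Given cutoffs $\delta\in\mathbb R^C$, let $\chi_i(\delta)$ be $i$'s favorite option among $0$ and the colleges with $v_{ci}\ge\delta_c$. A matching $\mu$ is stable if and only if $\mu(i)=\chi_i(\delta)$ for all $i$, for some $\delta\ge T$ with $\delta_c=T_c$ at every college with a vacancy. One such vector is $\delta(\mu)$, whose entry for a full college is the lowest score in its class. We call it \emph{the cutoffs of $\mu$}.

\subsection{Match Probabilities at Given Cutoffs}

Let $\sigma_{ic}(\delta)=\PP(\chi_i(\delta)=c)$. These are the match probabilities of HSS, viewed as functions of the cutoffs. Choices are monotone: for any $S\subseteq\bC$,
\begin{equation}\label{eq:mono}
\chi_i(\delta)\in S,\quad \delta'\le\delta\text{ on }S,\quad \delta'\ge\delta\text{ off }S
\quad\Longrightarrow\quad \chi_i(\delta')\in S .
\end{equation}
Indeed, the old choice remains feasible, and no option outside $S$ becomes feasible. Each $\sigma_{ic}$ is absolutely continuous in each cutoff. Writing $\partial_d=\partial/\partial\delta_d$, we have $\partial_c\sigma_{ic}\le0$ and $\partial_d\sigma_{ic}\ge0$ for $d\ne c$.

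\section{The Exact Likelihood}\label{sec:lik}

Let $L^{\stu}(\mu)$, $L^{\col}(\mu)$, and $L^{\stab}(\mu)$ be the probabilities that $\mu$ is student-optimal, college-optimal, and stable. The first two sum to one over $\mu$. The third sums to the expected number of stable matchings.

\subsection{A Simple Example with Two Colleges}

Suppose that $C=2$ and that $\mu$ fills both colleges. Let $\Phi_c=\prod_{i\in\mu^{-1}(c)}\sigma_{ic}$. Then $-\partial_1\Phi_1$ is the density of the event that all of college 1's class choose it and the weakest has score $\delta_1$. This suggests that $L^{\stab}(\mu)=\int\Phi_0\,\partial_1\Phi_1\,\partial_2\Phi_2\,d\delta$.

A stable $\mu$ fails to be student-optimal exactly when the head of each waitlist attends the other college, so that the two can swap. Now let $\delta$ record the scores of these two students. The swap has probability $\int\Phi_0\,\partial_2\Phi_1\,\partial_1\Phi_2\,d\delta$, and hence
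\[
L^{\stu}(\mu)=\int\Phi_0\,\big(\partial_1\Phi_1\,\partial_2\Phi_2-\partial_2\Phi_1\,\partial_1\Phi_2\big)\,d\delta .
\]
As a check, take two students with opposite rankings, one seat per college, and independent uniform scores on $[0,1]$, with all matches acceptable. If $\mu$ gives both students their second choice, then $\Phi_1=(1-\delta_1)\delta_2$ and $\Phi_2=(1-\delta_2)\delta_1$. The formulas give $L^{\stab}=1/4$ and $L^{\stu}=0$, as they should.

\subsection{Formal Result}

Fix a matching $\mu$ and let $\bF$ be its set of full colleges. For $c,d\in\bF$, define
\begin{equation}\label{eq:K}
K^{\stu}_{cd}=-\sum_{j\in\mu^{-1}(c)}\frac{\partial_d\sigma_{jc}}{\sigma_{jc}},
\qquad
K^{\col}_{cd}=-\sum_{j\in\mu^{-1}(c)}\frac{\partial_c\sigma_{jd}}{\sigma_{jc}} .
\end{equation}
Let $K^{\stab}$ be the diagonal matrix formed by their common diagonal.

\begin{thm}\label{thm:exact}
Under Assumption~\ref{a:basic}, for every matching $\mu$ and each $\bullet\in\{\stu,\col,\stab\}$,
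\begin{equation}\label{eq:exact}
L^{\bullet}(\mu)=\int_{\prod_{c\in\bF}[T_c,\infty)}\ \prod_{i=1}^n\sigma_{i\mu(i)}(\delta)\,\det K^{\bullet}(\delta)\,d\delta_{\bF},
\end{equation}
where $\delta_c=T_c$ for $c\notin\bF$. For $\bullet=\stab$, the integral over a Borel subset $R$ is the probability that $\mu$ is stable with cutoffs in $R$.
\end{thm}

The denominators in \eqref{eq:K} cancel against the product in \eqref{eq:exact}, and the integrand is read after this cancellation. If $\bF$ is empty, \eqref{eq:exact} is just the product. The theorem covers one-to-one markets. It replaces a constrained integral over about $2nC$ latent variables by an integral of dimension at most $C$.

\section{Estimation in a Single Market}\label{sec:est}

Let the distribution of types depend on $\theta$ in a compact set $\Theta\subset\mathbb R^k$, with true value $\theta_0$ in the interior. Thresholds are known; unknown ones can be absorbed into the scores. We consider a sequence of markets with $n\to\infty$. The dimension $k$ is fixed, while the colleges, capacities, and covariates may change with $n$. Write $\uq=\min_cq_c$, and let $D_c(\theta,\delta)=\sum_i\sigma_{ic}(\theta,\delta)$ be expected demand.

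\subsection{Regularity Conditions}

The assumptions below hold for all large $n$ with a fixed constant $\kappa\in(0,1)$.

\begin{assm}\label{a:eq}
Total capacity is at most $n/\kappa$. There are cutoffs $\delta^0$ and a set $\bF\subseteq\bC$ such that (i) $\delta^0_c\ge T_c+\kappa$ and $D_c(\theta_0,\delta^0)=q_c$ for $c\in\bF$; and (ii) $\delta^0_c=T_c$ and $D_c(\theta_0,\delta^0)\le(1-\kappa)q_c$ for $c\notin\bF$.
\end{assm}

Thus $\delta^0$ clears the market in expectation, and no college is on the verge of filling. From now on, cutoffs outside $\bF$ are held at their thresholds unless stated otherwise, and $q$ denotes $(q_c)_{c\in\bF}$. Let $\omega_{ic}=\sigma_{ic}(\theta_0,\delta^0)$.

\begin{assm}\label{a:smooth}
Within sup-norm distance $\kappa$ of $(\theta_0,\delta^0)$, each $\sigma_{ic}$, $c\in\bC\cup\{0\}$, is three times continuously differentiable in $(\theta,\delta_\bF)$. Each partial derivative of order zero to three is bounded in absolute value by $\kappa^{-1}\prod_{d\in S\cup\{c\}}\omega_{id}$, where $S$ is the set of colleges whose cutoffs are differentiated.
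\end{assm}

In words, a cutoff matters to a student only in proportion to her chance of attending that college. Next, let $J=(-\partial_dD_c(\theta_0,\delta^0))_{c,d\in\bF}$.

\begin{assm}\label{a:jac}
$J'\mathbf 1\ge\kappa q$, and $J\rho\ge\kappa q$ for some $\rho\in[1,1/\kappa]^{\bF}$.
\end{assm}

The first inequality says that when a cutoff rises, some of those rejected leave for the outside option or a college with vacancies. The second says that some balanced increase in all cutoffs lowers demand at every full college.

Finally, let $\I_n=\sum_i\sum_{c:\omega_{ic}>0}\nabla\sigma_{ic}\nabla\sigma_{ic}'/\omega_{ic}$, with gradients in $(\theta,\delta_\bF)$ taken at $(\theta_0,\delta^0)$. This is the Fisher information of independent students facing fixed cutoffs. Put $Q=\diag(q)$ and $M=\diag(n\,\Id_k,Q)$.

\begin{assm}\label{a:id}
(i) $\I_n\succeq\kappa M$. (ii) $|\sigma_{ic}(\theta,\delta)-\sigma_{ic}(\theta',\delta)|\le|\theta-\theta'|/\kappa$ for all $\theta,\theta',\delta$. (iii) For every $\varepsilon>0$,
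\[
\liminf_n\ \inf_{|\theta-\theta_0|\ge\varepsilon,\ \delta_\bF\ge T_\bF}\ \frac1n\sum_i\sum_c|\sigma_{ic}(\theta,\delta)-\omega_{ic}|>0 .
\]
\end{assm}

Parts (i) and (iii) state that match probabilities identify $\theta$, locally and globally, when cutoffs are unknown. This is where exclusion restrictions and normalizations such as those of HSS enter.

Consider the probit specification of HSS with bounded covariates, variances bounded away from zero, a fixed number of colleges, capacities proportional to $n$, and bounded $\delta^0$. The functions $\sigma_{ic}$ are smooth, and $\omega_{ic}$ and $\partial_c\sigma_{i0}$ are bounded away from zero. This gives Assumption~\ref{a:smooth} and the first half of Assumption~\ref{a:jac}. The second half follows with $\rho$ proportional to $J^{-1}q$.

With many colleges, Assumption~\ref{a:smooth} holds for the same reason if each student considers a known set of bounded size. It also allows every student to consider every college. Suppose that, given a latent variable, tastes are logit with weight one on the outside option and weights $b_{ic}=\bar b_{ic}e^{g_{ic}(\theta)}$, where the constants $\bar b_{ic}$ have a bounded sum over $c$. Suppose also that colleges are then feasible independently of each other and of tastes, with probabilities $p_{ic}(\theta,\delta_c)$ bounded away from zero near $(\theta_0,\delta^0)$. Then
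\[
\sigma_{ic}=\EE\int_0^\infty p_{ic}b_{ic}e^{-(1+b_{ic})t}\prod_{d\ne c}\big[1-p_{id}(1-e^{-b_{id}t})\big]\,dt ,
\]
and $\sigma_{i0}$ has a similar form. If $g$ and $p$ have bounded derivatives of order zero to three, then $\omega_{ic}$ is of order $\bar b_{ic}$, and each derivative of the $d$th factor is at most $\bar b_{id}$ times a polynomial in $t$. The assumption follows.

\subsection{Efficient Estimation under Deferred Acceptance}

Define
\[
\I_n^*=n^{-1}\big(\I_{n,\theta\theta}-\I_{n,\theta\delta}\,\I_{n,\delta\delta}^{-1}\,\I_{n,\delta\theta}\big).
\]
Its eigenvalues are bounded and bounded away from zero. Fix a bounded prior density $\pi$ on $\Theta$ that is continuous and positive at $\theta_0$. Limits are under $\theta_0$.

\begin{thm}\label{thm:main}
Suppose that Assumptions~\ref{a:basic} and \ref{a:eq}--\ref{a:id} hold and $\uq/\log n\to\infty$. Let $\mu$ be student-optimal and $L=L^{\stu}$, or let $\mu$ be college-optimal and $L=L^{\col}$. There are random vectors $\Delta_n=\Delta_n(\mu)$ with $(\I_n^*)^{-1/2}\Delta_n\Rightarrow N(0,\Id_k)$ such that:
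\begin{enumerate}
\item[(i)] for every bounded sequence $h_n$,
\[
\log\frac{L(\theta_0+h_n/\sqrt n;\mu)}{L(\theta_0;\mu)}=h_n'\Delta_n-\tfrac12h_n'\I_n^*h_n+o_p(1);
\]
\item[(ii)] under the posterior proportional to $\pi(\theta)L(\theta;\mu)$, the law of $\sqrt n(\theta-\theta_0)$ is within $o_p(1)$ of $N\big((\I_n^*)^{-1}\Delta_n,(\I_n^*)^{-1}\big)$ in total variation;
\item[(iii)] if $\hat\theta$ is the posterior mean, or maximizes $L$ over $\Theta\cap n^{-1}\mathbb Z^k$, then
$\sqrt n(\hat\theta-\theta_0)=(\I_n^*)^{-1}\Delta_n+o_p(1)$.
\end{enumerate}
\end{thm}

Part (i) is local asymptotic normality. By the convolution theorem (van der Vaart and Wellner, 1996, Section 3.11), along any subsequence with $\I_n^*\to\I^*$, the limit law of every regular estimator is $N(0,(\I^*)^{-1})$ convolved with some other law. Part (iii) therefore says that $\hat\theta$ is efficient. By (ii) and (iii), equal-tailed credible intervals have their nominal coverage in the limit.

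The bound treats the cutoffs as free parameters, although $\theta$ and the capacities determine them in the continuum. The market-clearing equations thus add no first-order information about $\theta$.

\subsection{Unknown Selection of a Stable Matching}

The Gibbs sampler of HSS draws latent utilities subject to the stability of the observed matching. Its target is the \emph{stability posterior}, proportional to $\pi(\theta)L^{\stab}(\theta;\mu)$.

\begin{thm}\label{thm:stab}
Suppose that Assumptions~\ref{a:basic} and \ref{a:eq}--\ref{a:id} hold and $\uq/(\sqrt n\log n)\to\infty$. Let $\mu$ be a stable matching selected by any rule, which may be random and may depend on all types. Then Theorem~\ref{thm:main}(ii) holds for the stability posterior and (iii) holds for its mean, with $\Delta_n$ evaluated at the student-optimal matching of the same market.
\end{thm}

In particular, the procedure is valid with a fixed number of large colleges. Under the theorem's condition, not knowing the selection rule costs nothing to first order. The next result shows that the condition cannot be relaxed by more than its logarithmic factor.

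\begin{prop}\label{prop:fail}
There is $\beta>0$ with the following property. For every $a>0$, there is a sequence of logit markets satisfying Assumptions~\ref{a:basic} and \ref{a:eq}--\ref{a:id}, with $k=1$, $\I_n^*=\I^*=16/5$, and $\uq\sim\sqrt n/(10a)$, such that at the student-optimal matching the stability posterior of $\sqrt n(\theta-\theta_0)$ is within $o_p(1)$ in total variation of
\[
N\big((\Delta_n-a\beta)/\I^*,\ 1/\I^*\big).
\]
\end{prop}

The limiting coverage of equal-tailed intervals is then below the nominal level, and it tends to zero as $a$ grows. Theorem~\ref{thm:main} still applies to these markets. The bias arises because the stability posterior favors parameter values that generate more stable matchings. The example locates the threshold. It does not show that the bias is large in any given application.

\subsection{Practical Issues}

\noindent\textbf{Correcting the Sampler.} The proof of Theorem~\ref{thm:exact} gives a way to impose student-optimality without evaluating the integral. Let each college point to the current match of the head of its waitlist. Start from latent utilities for which this graph has no cycle, update them one at a time subject to stability, and reject any update that creates a cycle. The exact posterior is invariant for the resulting chain. We make no claim about its mixing time.

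\medskip
\noindent\textbf{College-specific Parameters.} With a fixed number of colleges, $\theta$ may include any identified college-specific coefficients. When the number of colleges grows, our asymptotic results allow a free cutoff for each full college, but not a free college effect in student utility.

\section{Concluding Remarks}\label{sec:conc}

The outcome of deferred acceptance has an explicit likelihood in every finite market with independent students. In regular parametric models, this likelihood gives efficient estimates of both sides' preferences from one market, even when capacities grow only slightly faster than $\log n$. Conditioning on stability alone does as well when colleges are large enough, and it then requires no knowledge of the selection rule.

Theorem~\ref{thm:exact} also holds with bounded capacities and with nonparametric distributions. Our asymptotic theory covers neither case, and the formula is a natural starting point for both.

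\appendix
\section*{Appendix}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We ignore the null event that two scores at a college coincide or that a score equals a threshold.

\emph{Step 1: optimality and cycles.} Let $\nu\ne\nu'$ be stable, with every student weakly preferring $\nu'$. Let $S$ be the set of colleges whose classes differ. In passing from $\nu$ to $\nu'$, every mover enters a college on whose waitlist she was. Such a college was full, so it loses at least as many students as it gains. Total gains equal the number of movers, which is at least total losses. Hence every college in $S$ is full under both matchings, it both gains and loses students, and every mover goes from $S$ to $S$.

For a stable $\mu$, define two graphs. In the \emph{student graph}, a college with a nonempty waitlist points to the match of its head. In the \emph{college graph}, a full college $c$ points to the option that its weakest student would choose at $\delta(\mu)$ if $c$ were removed. Only full colleges point, each at most once and never to itself. Cycles are therefore disjoint and lie in $\bF$.

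We claim that $\mu$ is student-optimal if and only if the student graph has no cycle. Given a cycle, lower each cutoff on it to the score of the head of the waitlist. These heads are distinct, each moves to the college whose waitlist she heads, and nobody else moves. Enrollments are unchanged, so the result is a stable matching that some students prefer. Conversely, suppose that the student-optimal matching $\nu'$ differs from $\mu$, and let $d\in S$. Under $\nu'$, college $d$ admits someone from its $\mu$-waitlist. The head of that waitlist must be a mover, or she would block $\nu'$ with $d$. So $d$ points into $S$. As this holds for all $d\in S$, there is a cycle.

Likewise, $\mu$ is college-optimal if and only if the college graph has no cycle. Given a cycle, raise its cutoffs slightly. The weakest students move along the cycle and nobody else moves, which gives a stable matching that is worse for them. Conversely, suppose that the college-optimal matching $\nu$ differs from $\mu$, and let $c\in S$. Some member of $\mu^{-1}(c)$ is on $c$'s waitlist under $\nu$, so $\delta_c(\nu)>\delta_c(\mu)$. Off $S$, the two cutoff vectors agree. The weakest student $j$ of $\mu^{-1}(c)$ therefore moves, and $\nu(j)\in S\setminus\{c\}$ is feasible for her at $\delta(\mu)$. If $c$ pointed to an option outside $S$, then $j$ would prefer that option to $\nu(j)$ and it would be feasible at $\delta(\nu)$, a contradiction. So every $c\in S$ points into $S$, and there is a cycle.

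\emph{Step 2: inclusion--exclusion.} Let $\tau$ be a permutation of $\bF$ with $z(\tau)$ cycles of length at least two. Let $E^{\stu}_\tau$ be the event that $\mu$ is stable and $\tau(c)$ points to $c$ in the student graph whenever $\tau(c)\ne c$. Let $E^{\col}_\tau$ be the event that $\mu$ is stable and $c$ points to $\tau(c)$ in the college graph whenever $\tau(c)\neq c$. For a stable $\mu$, the permutations whose event occurs correspond to the subsets of the graph's cycles. By Step 1,
\begin{equation}\label{eq:ie}
L^{\bullet}(\mu)=\sum_\tau(-1)^{z(\tau)}\,\PP(E^\bullet_\tau),\qquad\bullet\in\{\stu,\col\}.
\end{equation}
The term for the identity permutation is $L^{\stab}(\mu)$.

\emph{Step 3: the individual terms.} Fix a student $j$, a college $d$, and the other cutoffs $\delta_{-d}$. Let $y$ be her best feasible option other than $d$, and let $f_{dj}$ be the density of $v_{dj}$. She chooses $d$ if $u_{jd}>u_{jy}$ and $v_{dj}\ge\delta_d$, and she chooses $y$ otherwise. So for almost every $\delta_d$ and all $c\ne d$,
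\begin{equation}\label{eq:der}
\begin{aligned}
-\partial_d\sigma_{jd}&=f_{dj}(\delta_d)\,\PP(u_{jd}>u_{jy}\mid v_{dj}=\delta_d),\\
\partial_d\sigma_{jc}&=f_{dj}(\delta_d)\,\PP(u_{jd}>u_{jy},\ y=c\mid v_{dj}=\delta_d).
\end{aligned}
\end{equation}

Partition $E^{\stu}_\tau$ by the identity of one student $j_c\in\mu^{-1}(c)$ for each $c\in\bF$: the weakest student of $c$ if $\tau(c)=c$, and the head of $\tau(c)$'s waitlist otherwise. Put $\delta_{\tau(c)}=v_{\tau(c)j_c}$. The cell of the partition indexed by $(j_c)$ is the event that:
\begin{enumerate}
\item[(a)] $\delta\ge T$, and every student $i$ other than the $j_c$ chooses $\mu(i)$ at $\delta$;
\item[(b)] each $j_c$ chooses $\tau(c)$ at $\delta$, and her next best feasible option is $c$ if $\tau(c)\ne c$.
\end{enumerate}
The cell implies (a) and (b) because at $\delta$ each student's match is feasible, and a college is feasible for a member of its waitlist only if she is the designated head. Conversely, under (a) and (b), slightly raising $\delta_d$ for each $d$ not fixed by $\tau$ makes everyone choose according to $\mu$. So $\mu$ is stable, and the $j_c$ have the stated roles.

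The scores that define $\delta$ belong to distinct students. They are thus independent, and types remain independent conditional on them. By \eqref{eq:der},
\[
\PP(E^{\stu}_\tau)=\sum_{(j_c)}\int\prod_{i\notin\{j_c\}}\sigma_{i\mu(i)}\prod_{c\in\bF}|\partial_{\tau(c)}\sigma_{j_cc}|\,d\delta_\bF
=\int\prod_i\sigma_{i\mu(i)}\prod_{c\in\bF}|K^{\stu}_{c\tau(c)}|\,d\delta_\bF .
\]
For $E^{\col}_\tau$, let $j_c$ be the weakest student of $c$ and put $\delta_c=v_{cj_c}$. Condition (b) now says that $j_c$ chooses $c$, with next best option $\tau(c)$ if $\tau(c)\ne c$. Her factor is $|\partial_c\sigma_{j_c\tau(c)}|$, which gives the same formula with $K^{\col}$.

Both matrices have nonnegative diagonal entries and nonpositive off-diagonal entries. Hence $(-1)^{z(\tau)}\prod_c|K_{c\tau(c)}|=\operatorname{sgn}(\tau)\prod_cK_{c\tau(c)}$, and \eqref{eq:ie} is the Leibniz expansion of \eqref{eq:exact}. For the identity permutation, $\delta=\delta(\mu)$, which proves the last claim.
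\end{proof}

\subsection*{Preliminaries for Section~\ref{sec:est}}

From here on, Assumptions~\ref{a:basic} and \ref{a:eq}--\ref{a:id} hold, $\uq/\log n\to\infty$, and $n$ is large. The symbols $\lesssim$ and $O(\cdot)$ hide constants that do not depend on $n$, the student, or the college. Note that $C\lesssim n/\uq$, so $C\log n=o(n)$. Let $r=r_n\to0$ satisfy $r^2\uq/\log n\to\infty$. Let $\mathcal N$ be the sup-norm ball of radius $2r/\kappa$ around $(\theta_0,\delta^0)$. Write $\ell(\theta,\delta;\mu)=\sum_i\log\sigma_{i\mu(i)}(\theta,\delta)$ and $q(S)=\sum_{c\in S}q_c$. For matrices, $\|\cdot\|$ is the Euclidean operator norm.

The indices $e,f$ range over the coordinates of $(\theta,\delta_\bF)$, and $M_e$ is the corresponding diagonal entry of $M$. For student $i$ and option $c$, put $w^{ic}_e=1$ if $e$ is a coordinate of $\theta$ or $e=c$, and $w^{ic}_e=\omega_{ie}$ otherwise. Let $w^{ic}(e_1,\dots,e_m)$ be the product of these weights over the \emph{distinct} indices listed. For $m\le2$ and every matching $\mu$,
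\begin{equation}\label{eq:w}
\sum_fw^{ic}(e_1,\dots,e_m,f)\lesssim w^{ic}(e_1,\dots,e_m),
\qquad \sum_iw^{i\mu(i)}_e\le2M_e .
\end{equation}
Assumption~\ref{a:smooth} reads $|\partial_{e_1}\cdots\partial_{e_m}\sigma_{ic}|\lesssim\omega_{ic}\,w^{ic}(e_1,\dots,e_m)$. Thus $\sigma_{ic}=(1+O(r))\omega_{ic}$ on $\mathcal N$. All weights are at most one, so the chain rule gives, on $\mathcal N$ and for $\omega_{ic}>0$,
\begin{equation}\label{eq:log}
|\partial_{e_1}\cdots\partial_{e_m}\log\sigma_{ic}|\lesssim w^{ic}(e_1,\dots,e_m),\qquad1\le m\le3 .
\end{equation}
We repeatedly use the bound $|a'Xa|\le\sum_ea_e^2\sum_f|X_{ef}|$ for symmetric $X$. For example, row $e$ of $\I_n$ has absolute sum $O(M_e)$, so $\I_n\preceq O(1)M$.

For a box $B$ of cutoffs, let $Y_{ic}$ indicate that $i$ chooses $c$ at some but not all points of $B$, and let $Y_i=\max_cY_{ic}$. Put $Z_{ie}(B)=Y_i$ for a coordinate $e$ of $\theta$, and $Z_{ie}(B)=Y_{ie}+\omega_{ie}Y_i$ for $e\in\bF$. If $i$ makes two different choices $c,c'$ on $B$, then
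\begin{equation}\label{eq:Z1}
w^{ic}_e+w^{ic'}_e\le2Z_{ie}(B).
\end{equation}
By monotonicity, $\EE_\theta Y_{ic}$ is the difference between the values of $\sigma_{ic}$ at two corners of $B$. If $\{\theta\}\times B\subseteq\mathcal N$ and $B$ has sides $O(t)$, it follows that
\begin{equation}\label{eq:Z2}
\EE_\theta Z_{ie}(B)\lesssim t\,m_{ie},
\end{equation}
where $m_{ie}=1$ for coordinates of $\theta$ and $m_{ie}=\omega_{ie}$ for $e\in\bF$. Note that $\sum_im_{ie}=M_e$.

For a box $R$, let $L_R^\bullet(\theta;\mu)$ be the integral \eqref{eq:exact} restricted to $R$ if the set of full colleges of $\mu$ is $\bF$, and zero otherwise. The integrand can be negative, so restricting it takes some care.

\begin{lem}\label{l:loc}
Let $(\theta,\delta^*)$ be within sup-norm distance $r^2$ of $(\theta_0,\delta^0)$, and let $R$ be the box with corners $\delta^\pm=\delta^*\pm r\rho$. There is a constant $\gamma>0$ such that, with $\epsilon_n=C\exp(-\gamma r^2\uq)$, the following hold uniformly in $(\theta,\delta^*)$.
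\begin{enumerate}
\item[(a)] With $\PP_\theta$-probability $1-O(\epsilon_n)$, every stable matching fills exactly $\bF$ and has cutoffs in $R$. The same holds after deleting one or two given students.
\item[(b)] $\sum_\mu|L^\bullet(\theta;\mu)-L^\bullet_R(\theta;\mu)|$ is $O(\epsilon_n)$ for $\bullet\in\{\stu,\col\}$, and $O((n+1)^C\epsilon_n)$ for $\bullet=\stab$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $\epsilon_n$ vanishes faster than any power of $n$. Taylor expansion and \eqref{eq:w} give $D_c(\theta,\delta^\pm)=q_c\mp r(J\rho)_c+O(r^2q_c)$ for $c\in\bF$. For $c\notin\bF$, we have $D_c(\theta,\delta^+)\le(1-\kappa+O(r))q_c$. By Assumption~\ref{a:jac},
\[
D_c(\theta,\delta^+)\le(1-\kappa r/2)q_c\ \ (c\in\bC),\qquad D_c(\theta,\delta^-)\ge(1+\kappa r/2)q_c\ \ (c\in\bF).
\]
For nonempty $S\subseteq\bC$, let $U_S$ be the event that at least $q(S)$ students choose in $S$ at $\delta^+$. For nonempty $S\subseteq\bF$, let $V_S$ be the event that at most $q(S)$ students choose in $S$ at $\delta^-$; otherwise let $V_S$ be empty. Each count is a sum of independent indicators. By Chernoff's bound, each event has probability at most $\exp(-\gamma r^2q(S))$. Deleting two students does not affect this, because $r\uq\to\infty$. Hence
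\begin{equation}\label{eq:UV}
\sum_{S\ne\emptyset}2^{|S|}\big(\PP_\theta(U_S)+\PP_\theta(V_S)\big)\le2\big[(1+2e^{-\gamma r^2\uq})^C-1\big]\lesssim\epsilon_n .
\end{equation}

(a) Let $\delta\in\mathbb R^C$ be the cutoffs of a stable matching. If $S=\{c\in\bC:\delta_c>\delta^+_c\}$ is nonempty, its colleges are full, and \eqref{eq:mono} implies $U_S$. If $S=\{c\in\bF:\delta_c<\delta^-_c\}$ is nonempty, \eqref{eq:mono} implies $V_S$. A full college outside $\bF$ almost surely belongs to the first set, and a college in $\bF$ with a vacancy belongs to the second. Now apply \eqref{eq:UV}.

(b) A stable matching is determined by its cutoffs, so there are at most $(n+1)^C$ of them. The case $\bullet=\stab$ then follows from (a) and the last claim of Theorem~\ref{thm:exact}.

For the other cases, let $L^{[S]}$ be the law of the same deferred acceptance outcome when the thresholds are changed to $\delta^+$ on $S\subseteq\bF$ and to $\delta^-$ on $\bF\setminus S$. Expand the indicator of $R$ as $\prod_c(1\{\delta_c\ge\delta_c^-\}-1\{\delta_c>\delta^+_c\})$ and apply Theorem~\ref{thm:exact} to each modified market. For $\mu$ that fills exactly $\bF$, this gives
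\[
L^\bullet_R(\theta;\mu)=\sum_{S\subseteq\bF}(-1)^{|S|}L^{[S]}(\theta;\mu).
\]
Consider $S=\emptyset$. On the event in (a), each stable matching of the original market is stable in the modified one. Enrollments are the same in all stable matchings, so every stable matching of the modified market fills exactly $\bF$, and is therefore stable in the original market. The two outcomes then coincide. So the term $S=\emptyset$ differs from $L^\bullet$ by $O(\epsilon_n)$ in total.

Now let $S\ne\emptyset$. If the modified outcome fills exactly $\bF$, then almost surely the set $S'$ on which its cutoffs exceed $\delta^+$ contains $S$, and $U_{S'}$ occurs. The total mass of all these terms is thus at most $\sum_{S'\neq\emptyset}2^{|S'|}\PP_\theta(U_{S'})\lesssim\epsilon_n$.
\end{proof}

Let $\mu^0(i)=\chi_i(\delta^0)$. These choices are independent, although they need not respect capacities.

\begin{lem}\label{l:curv}
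There is a nonrandom set $\mathcal G$ of matchings such that, uniformly over $|\theta-\theta_0|\le r^2$, all stable matchings belong to $\mathcal G$ and differ from $\mu^0$ for $O(rn)$ students, with $\PP_\theta$-probability tending to one. Each $\mu\in\mathcal G$ fills exactly $\bF$. For such $\mu$, on all of $\mathcal N$ and for all three matrices $K$, the function $\ell$ is finite, $\det K>0$, and
\begin{gather}
\|M^{-1/2}(\nabla^2\ell+\I_n)M^{-1/2}\|\lesssim r,\label{eq:hess}\\
\|M^{-1/2}(\nabla^2\log\det K)M^{-1/2}\|\lesssim1/\uq,\qquad|M^{-1/2}\nabla\log\det K|^2\lesssim C/\uq .\label{eq:det}
\end{gather}
\end{lem}

\begin{proof}
Let $\mathcal G$ be the set of matchings with the listed properties, for large enough implied constants. Let $R_0$ be the box of Lemma~\ref{l:loc} centered at $\delta^0$. By that lemma, \eqref{eq:Z2}, Chernoff's bound, and a union bound, with probability tending to one all stable matchings fill exactly $\bF$ and have cutoffs in $R_0$, and
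\begin{equation}\label{eq:few}
\sum_iZ_{ie}(R_0)\lesssim rM_e\quad\text{for all }e .
\end{equation}
In particular, they differ from $\mu^0$ for $O(rn)$ students. If $\omega_{ic}=0$, then almost surely $i$ does not choose $c$ at the corner of $R_0$ most favorable to $c$, and hence nowhere in $R_0$. So $\ell$ is finite.

\emph{The Hessian of $\ell$.} Let $X_i=-M^{-1/2}\nabla^2\log\sigma_{i\mu^0(i)}(\theta_0,\delta^0)M^{-1/2}$ and $W_i=\diag(w_e^{i\mu^0(i)}/M_e)$. By \eqref{eq:w} and \eqref{eq:log}, $X_i=W_i^{1/2}G_iW_i^{1/2}$ for some symmetric $G_i$ with $\|G_i\|\lesssim1$. Therefore $\|X_i\|\lesssim1/\uq$ and $X_i^2\preceq O(1/\uq)W_i$. Also, $\sum_i\EE_\theta W_i\preceq O(1)\Id$. The information equality gives $\sum_i\EE_\theta X_i=M^{-1/2}\I_nM^{-1/2}+O(r)$ in operator norm.

The matrix Bernstein inequality (Tropp, 2012, Theorem 1.4) states the following. For independent, centered, symmetric $p\times p$ matrices of norm at most $b$, whose expected squares sum to a matrix of norm at most $v$, the sum has norm above $t$ with probability at most $2p\exp(-t^2/(2v+2bt/3))$. Here $b,v\lesssim1/\uq$ and $p\lesssim n$, so taking $t=r$ proves \eqref{eq:hess} for $\mu^0$ at $(\theta_0,\delta^0)$.

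Replacing $\mu^0$ by a stable $\mu$ changes row $e$ of the Hessian by $O(rM_e)$ in absolute sum, by \eqref{eq:log}, \eqref{eq:Z1}, and \eqref{eq:few}. Moving to another point of $\mathcal N$ does the same, by \eqref{eq:w} and \eqref{eq:log} with $m=3$. This proves \eqref{eq:hess}.

\emph{The determinant.} Write $K_{cd}=\sum_{j\in\mu^{-1}(c)}k_{jcd}$ as in \eqref{eq:K}. In all three cases, Assumption~\ref{a:smooth} and the quotient rule give
\begin{equation}\label{eq:k}
|\partial_{e_1}\cdots\partial_{e_m}k_{jcd}|\lesssim w^{jc}(d,e_1,\dots,e_m),\qquad0\le m\le2 .
\end{equation}
Evaluate first at $\mu^0$ and $(\theta_0,\delta^0)$. Then $(K^{\stu}\rho)_c$ and $(K^{\col}\mathbf1)_c$ are sums of bounded independent terms. Their variances are $O(q_c)$, and their means are $(J\rho)_c+O(rq_c)$ and $(J'\mathbf 1)_c+O(rq_c)$. By Bernstein's inequality and a union bound, both exceed $3\kappa q_c/4$ for every $c$, with probability tending to one. Passing to a stable $\mu$ and to any point of $\mathcal N$ changes them by $O(rq_c)$, by \eqref{eq:few} and \eqref{eq:k}. Thus
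\[
K^{\stab}\rho\ge K^{\stu}\rho\ge\kappa q/2,\qquad K^{\col}\mathbf1\ge\kappa q/2 .
\]
A matrix with nonpositive off-diagonal entries that maps some positive vector to a positive vector has a positive determinant and a nonnegative inverse (Berman and Plemmons, 1994, Chapter 6). So in each case $\det K>0$, and $K^{-1}Q$ is nonnegative with bounded row sums.

Fix a direction $a$ and put $N_j^2=\sum_ew^{j\mu(j)}_ea_e^2$, so that $\sum_jN_j^2\le2a'Ma$. For $m=1,2$, let $K^{(m)}$ be the $m$th derivative of $K$ along $a$, and let $H_m=Q^{-1}K^{(m)}K^{-1}Q$. By \eqref{eq:w} and \eqref{eq:k}, row $c$ of $H_m$ has absolute sum $\lesssim q_c^{-1}\sum_{j\in\mu^{-1}(c)}N_j^m$. The first two derivatives of $\log\det K$ along $a$ are $\tr H_1$ and $\tr H_2-\tr H_1^2$. Since $|\tr H_1^2|$ is at most the sum of the squared entries of $H_1$, the Cauchy--Schwarz inequality gives
\[
|\tr H_1|^2\lesssim(C/\uq)\,a'Ma,\qquad|\tr H_2|+|\tr H_1^2|\lesssim a'Ma/\uq .
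\]
This is \eqref{eq:det}.
\end{proof}

The next lemma has no dependence on the number of variables being integrated out.

\begin{lem}\label{l:int}
Let $\Xi$ be a compact box. Let $\phi(h,\xi)$ be twice continuously differentiable for $h$ in a ball around $0$ and $\xi\in\Xi$. Suppose that $\|\nabla^2\phi+\diag(H,H')\|\le\eta\le\kappa/2$, where $H$ and $H'$ are constant blocks and $H'\succeq\kappa\,\Id$. Then $\psi(h)=\log\int_\Xi e^{\phi(h,\xi)}d\xi$ satisfies $\|\nabla^2\psi+H\|\le2\eta$. If $\tilde\phi$ satisfies the same hypothesis, then $|\nabla\tilde\psi(0)-\nabla\psi(0)|\le2\sup|\nabla(\tilde\phi-\phi)|$.
\end{lem}

\begin{proof}
For fixed $h$, consider the probability on $\Xi$ proportional to $e^\phi$. Its log density has Hessian at most $-(\kappa/2)\Id$, and $\Xi$ is convex. The inequality of Brascamp and Lieb (1976) gives $\operatorname{Var}(g)\le(2/\kappa)\EE|\nabla_\xi g|^2$ for continuously differentiable $g$. For a unit direction $a$ in $h$, we have $|\nabla_\xi\partial_a\phi|\le\eta$ and $\partial_a^2\psi=\EE\partial_a^2\phi+\operatorname{Var}(\partial_a\phi)$. The variance is at most $2\eta^2/\kappa\le\eta$, which proves the first claim.

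For the second, put $g=\tilde\phi-\phi$ and $\phi_t=\phi+tg$ for $t\in[0,1]$. Each $\phi_t$ satisfies the hypothesis, and
\[
\Big|\frac{d}{dt}\partial_a\psi_t(0)\Big|=\big|\EE_t\partial_ag+\operatorname{Cov}_t(\partial_a\phi_t,g)\big|\le(1+2\eta/\kappa)\sup|\nabla g| .\qedhere
\]
\end{proof}

\begin{lem}\label{l:far}
Let $\mu$ be any selection of a stable matching, with probability mass function $P_0$ under $\theta_0$. For every $\varepsilon>0$, with probability tending to one,
\begin{equation}\label{eq:far}
\sup_{|\theta-\theta_0|\ge\varepsilon}L^{\stab}(\theta;\mu)\le e^{-\sqrt n}P_0(\mu).
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{l:loc}, we may restrict attention to matchings that fill exactly $\bF$. Cover $\{\theta\in\Theta:|\theta-\theta_0|\ge\varepsilon\}$ by $O(n^{2k})$ balls of radius $n^{-2}$ with centers in that set. For each center $\theta'$ and each $c\in\bF$, cut $[T_c,\infty)$ into at most $n^2$ intervals, each containing at most $1/n$ of the scores at $c$ in $\PP_{\theta'}$-expectation. Products of these intervals are \emph{cells}. The number of pairs of a center and a cell is $O(n^{2k+2C})=e^{o(n)}$.

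For a cell with corners $\delta'\le\delta''$, where $\delta''$ may have infinite entries, put
\[
p_{ic}=\sigma_{ic}\big(\theta',(\delta'_c,\delta''_{-c})\big)+n^{-2}/\kappa ,
\]
using the corner $\delta''$ for options outside $\bF$. If $\mu$ is stable with cutoffs in the cell, then by \eqref{eq:mono} each $i$ chooses $\mu(i)$ at the corner used for $p_{i\mu(i)}$. By independence and Assumption~\ref{a:id}(ii), the supremum in \eqref{eq:far} is at most
\[
\Lambda(\mu)=\sum_{\text{centers, cells}}\ \prod_ip_{i\mu(i)} .
\]

Fix a center and a cell. If $i$ chooses $c$ at the corner used for $p_{ic}$, then either $c=\chi_i(\delta'')$ or $v_{ci}\in[\delta'_c,\delta''_c)$. Hence $\sum_i(\sum_cp_{ic}-1)=O(1)$. Moreover, $p_{ic}\ge\sigma_{ic}(\theta',\delta')$. So $\prod_ip_{i\mu(i)}$ is $O(1)$ times a product probability $\tilde P$ on assignments, and the total variation distances between the marginals $\tilde P_i$ and $\sigma_{i\cdot}(\theta',\delta')$ sum to $O(1)$. Let $A_i=\{c:\tilde P_i(c)>\omega_{ic}\}$ and
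\[
t(\mu)=\sum_i\Big(1\{\mu(i)\in A_i\}-\sum_{c\in A_i}\omega_{ic}\Big).
\]
By Assumption~\ref{a:id}(iii), the mean of $t$ under $\tilde P$ is at least $\zeta n$, for some $\zeta>0$ that depends only on $\varepsilon$. Under $\theta_0$, $t(\mu^0)$ has mean zero.

Let $\mathcal A$ be the set of matchings at which all $e^{o(n)}$ of these statistics are at most $\zeta n/2$. Hoeffding's inequality gives $\sum_{\mu\in\mathcal A}\Lambda(\mu)\le\exp(o(n)-\zeta^2n/2)$. It also shows that all the statistics are at most $\zeta n/4$ at $\mu^0$, with probability tending to one. Since $\mu$ and $\mu^0$ differ for $o(n)$ students by Lemma~\ref{l:curv}, $P_0(\mathcal A)\to1$. Finally,
\[
P_0\big(\mu\in\mathcal A,\ \Lambda(\mu)>e^{-\sqrt n}P_0(\mu)\big)\le e^{\sqrt n}\sum_{\mu\in\mathcal A}\Lambda(\mu)\to0 .\qedhere
\]
\end{proof}

\subsection*{Proofs of the Results in Section~\ref{sec:est}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
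By a diagonal argument, choose $r\to0$ so slowly that $r^2\uq/\log n\to\infty$, $r^3\sqrt n\to\infty$, and \eqref{eq:far} holds for $\varepsilon=r^3$ with probability tending to one. Any slower sequence also works. Write $\theta_h=\theta_0+h/\sqrt n$.

\emph{Step 1: a change of variables.} Let $A^*=-\I_{n,\delta\delta}^{-1}\I_{n,\delta\theta}$, and fix a constant $\lambda$ with $\I_n\preceq\lambda M$. Then $\|Q^{1/2}A^*\|\lesssim\sqrt n$. The entries of $A^*$ need not be bounded, so we approximate it. Let
\[
B=\Id-(\lambda Q)^{-1}\I_{n,\delta\delta},\qquad A=-\sum_{j=0}^{m-1}B^j(\lambda Q)^{-1}\I_{n,\delta\theta}.
\]
Then $A^*-A=B^mA^*$ and $\|Q^{1/2}BQ^{-1/2}\|\le1-\kappa/\lambda$. Both $B$ and $Q^{-1}\I_{n,\delta\theta}$ have bounded absolute row sums, so those of $A$ are $e^{O(m)}$. Let $m\to\infty$ slowly enough that they are at most $1/r$. We still have $\|Q^{1/2}(A-A^*)\|=o(\sqrt n)$.

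For $|h|\le r^3\sqrt n$, substitute
\[
\theta=\theta_h,\qquad\delta=\delta^0+Ah/\sqrt n+Q^{-1/2}\xi,\qquad\xi\in\Xi=\{\xi:|\xi_c|\le r\rho_c\sqrt{q_c}\}.
\]
These points lie in $\mathcal N$. For each $h$, the cutoffs range over a box $R(h)$ to which Lemma~\ref{l:loc} applies. Let $\Gamma$ be the linear part of the map $(h,\xi)\mapsto(\theta,\delta)$. Then $\|M^{1/2}\Gamma\|\lesssim1$ and
\[
\Gamma'\I_n\Gamma=\diag\big(\I_n^*,\ Q^{-1/2}\I_{n,\delta\delta}Q^{-1/2}\big)+o(1)
\]
in operator norm, because the identity is exact when $A=A^*$. Both blocks are at least $\kappa\,\Id$.

\emph{Step 2: curvature.} Write $\bar L(h;\mu)=L_{R(h)}(\theta_h;\mu)$. For $\mu\in\mathcal G$, this is a constant times $\int_\Xi e^\phi d\xi$, where $\phi=\ell+\log\det K$. Put $\Delta_n=\nabla_h\log\bar L(0;\mu)$ on $\mathcal G$, and $\Delta_n=0$ elsewhere. Lemmas~\ref{l:curv} and \ref{l:int} give
\begin{equation}\label{eq:quad}
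\log\frac{\bar L(h;\mu)}{\bar L(0;\mu)}=h'\Delta_n-\tfrac12h'\I_n^*h+o(1)|h|^2,
\end{equation}
uniformly over $\mu\in\mathcal G$ and $|h|\le r^3\sqrt n$.

\emph{Step 3: the law of $\Delta_n$.} Since $L(\theta_h;\cdot)$ is the law of a stable matching under $\theta_h$, Lemmas~\ref{l:loc}(b) and \ref{l:curv} imply that $\sum_{\mu\in\mathcal G}\bar L(h;\mu)\to1$ uniformly in $h$. Let $\bar P$ be the probability on $\mathcal G$ proportional to $\bar L(0;\cdot)$. It is within $o(1)$ of the true law in total variation. Exponentiating \eqref{eq:quad} and averaging under $\bar P$ gives
\[
\EE_{\bar P}\exp(h'\Delta_n)=(1+o(1))\exp(\tfrac12h'\I_n^*h),
\]
uniformly for bounded $h$. Convergence of moment generating functions yields $(\I_n^*)^{-1/2}\Delta_n\Rightarrow N(0,\Id_k)$ under $\bar P$, and hence under the true law.

\emph{Step 4: conclusion.} For each $|h|\le r^3\sqrt n$,
\begin{equation}\label{eq:err}
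\EE_{\theta_0}\frac{|L(\theta_h;\mu)-\bar L(h;\mu)|}{L(\theta_0;\mu)}\le\sum_\nu|L(\theta_h;\nu)-\bar L(h;\nu)| .
\end{equation}
By Lemma~\ref{l:loc}(b), the right side vanishes faster than any power of $n$, uniformly in $h$. In particular, $\bar L(0;\mu)/L(\theta_0;\mu)\to1$ in probability. Together with \eqref{eq:quad} and the tightness of $\Delta_n$, this proves (i).

Next, we claim that
\begin{equation}\label{eq:L1}
\int(1+|h|)\left|\frac{\pi(\theta_h)L(\theta_h;\mu)}{\pi(\theta_0)L(\theta_0;\mu)}-\exp\big(h'\Delta_n-\tfrac12h'\I_n^*h\big)\right|dh=o_p(1),
\end{equation}
where the ratio is zero if $\theta_h\notin\Theta$. On $|h|>r^3\sqrt n$, the ratio contributes $o_p(1)$ by \eqref{eq:far}, because $L\le L^{\stab}$ and $\Theta$ is bounded. The Gaussian term contributes $o_p(1)$ as well. On $|h|\le r^3\sqrt n$, the bound \eqref{eq:err} and Fubini's theorem let us replace the likelihood ratio by $(1+o_p(1))\bar L(h;\mu)/\bar L(0;\mu)$. By \eqref{eq:quad}, the difference in \eqref{eq:L1} then vanishes uniformly on bounded sets. With probability tending to one, it is also dominated by a constant times $\exp(|h||\Delta_n|-\kappa|h|^2/4)$. This proves \eqref{eq:L1}.

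The integral of the Gaussian term is bounded away from zero, so \eqref{eq:L1} gives (ii), and (iii) for the posterior mean. For the maximizer, sum \eqref{eq:err} over the $O(n^k)$ grid points with $|h|\le r^3\sqrt n$. Uniformly over these points, the likelihood ratio equals $(1+o_p(1))\bar L(h;\mu)/\bar L(0;\mu)+o_p(1)$. At the other grid points it is $o_p(1)$, by \eqref{eq:far}. The mesh in $h$ tends to zero, so \eqref{eq:quad} places the maximizer at $(\I_n^*)^{-1}\Delta_n+o_p(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $\mu^*$ be the student-optimal matching. We now have $C\log n/\uq\lesssim n\log n/\uq^2\to0$. So we may choose $r$ as in the previous proof, valid for both $\mu$ and $\mu^*$, with the additional property that $r^2\uq/(C\log n)\to\infty$. Then $(n+1)^C\epsilon_n$ also vanishes faster than any power of $n$. Let $R_0$ be the box of Lemma~\ref{l:loc} centered at $\delta^0$, with corners $\delta^\pm$. Put $t=b\log n/\uq$ for a large constant $b$, and note that $t=o(r)$.

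\emph{Step 1: deleting two students barely moves the cutoffs.} For $c\in\bF$, consider each interval $[x,x+t/2]\subseteq[\delta^-_c,\delta^+_c]$ with $x\in(t/2)\mathbb Z$. Call a student a \emph{witness} for it if she chooses in $\bF$ at $(x,\delta^-_{-c})$ but not at $(x+t/2,\delta^-_{-c})$. The first of these choices must be $c$. By \eqref{eq:mono}, a witness chooses $c$ at every $\delta\in R_0$ with $\delta_c\le x$, and chooses outside $\bF$ at every $\delta\in R_0$ with $\delta_c\ge x+t/2$.

The expected number of witnesses is the fall in $\sum_{d\in\bF}D_d$ across the interval. By Assumptions~\ref{a:smooth} and \ref{a:jac}, it is at least $\kappa q_ct/4$. For large $b$, Chernoff's bound shows that every interval has at least five witnesses with probability tending to one.

For students $i,j$, possibly equal, let $\delta^{ij}$ be the cutoffs of the student-optimal matching without them. Let $\mathcal E$ be the event that every interval has five witnesses and that the conclusion of Lemma~\ref{l:loc}(a) holds in the full market and in all these reduced markets. Then $\PP(\mathcal E)\to1$. We claim that on $\mathcal E$ the cutoffs $\delta$ of any stable matching satisfy
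\begin{equation}\label{eq:close}
\max_c|\delta_c-\delta^{ij}_c|\le t .
\end{equation}
Count only students other than $i$ and $j$. By \eqref{eq:mono}, demand for $c$ at the coordinatewise minimum $\delta\wedge\delta^{ij}$ is at most its demand at whichever vector has the lower $c$th entry. So at most $q(\bF)$ students choose in $\bF$ there. In the same way, at least $q(\bF)-2$ students choose in $\bF$ at the maximum $\delta\vee\delta^{ij}$, and they all do so at the minimum too. Thus at most two students choose in $\bF$ at the minimum but not at the maximum. If \eqref{eq:close} failed, some interval would lie between the two cutoffs of a college, and at least three of its witnesses would be such students. This proves the claim.

\emph{Step 2: comparing $\mu$ with $\mu^*$.} Let
\[
x_e=\sum_{i:\mu(i)\ne\mu^*(i)}\big(w_e^{i\mu(i)}+w_e^{i\mu^*(i)}\big),
\]
and let $B^{ij}$ be the sup-norm ball of radius $t$ around $\delta^{ij}$. On $\mathcal E$, \eqref{eq:Z1} and \eqref{eq:close} give
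\[
x_e^2\le4\sum_{i,j}Z_{ie}(B^{ij})\,Z_{je}(B^{ij})\,1\{\delta^{ij}\in R_0\}.
\]
The types of $i$ and $j$ are independent of $\delta^{ij}$. Conditioning on it and using \eqref{eq:Z2} and $Z_{ie}\le2$, we get $\EE[x_e^21_{\mathcal E}]\lesssim tM_e+t^2M_e^2$. By \eqref{eq:log},
\begin{equation}\label{eq:core}
\sup_{\mathcal N}\big|M^{-1/2}\nabla\big(\ell(\cdot;\mu)-\ell(\cdot;\mu^*)\big)\big|^2\lesssim\sum_e\frac{x_e^2}{M_e}=O_p(tC+t^2n)=o_p(1).
\end{equation}

\emph{Step 3: conclusion.} With probability tending to one, both $\mu$ and $\mu^*$ lie in $\mathcal G$. In the coordinates $(h,\xi)$ of the previous proof, put
\[
\phi=\ell(\cdot;\mu^*)+\log\det K^{\stu}(\cdot;\mu^*),\qquad\tilde\phi=\ell(\cdot;\mu)+\log\det K^{\stab}(\cdot;\mu).
\]
Both satisfy the hypothesis of Lemma~\ref{l:int} with $\eta=o(1)$. Hence \eqref{eq:quad} holds for $L^{\stab}_{R(h)}(\theta_h;\mu)$, with some vector $\tilde\Delta_n$ in place of $\Delta_n$. By \eqref{eq:det} and \eqref{eq:core}, $\sup|\nabla(\tilde\phi-\phi)|=o_p(1)$. The second part of Lemma~\ref{l:int} gives $\tilde\Delta_n=\Delta_n(\mu^*)+o_p(1)$.

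The law $P_0$ of $\mu$ satisfies $P_0\le L^{\stab}(\theta_0;\cdot)$. So \eqref{eq:err} holds for $L^{\stab}$, and \eqref{eq:far} holds with $L^{\stab}(\theta_0;\mu)$ in place of $P_0(\mu)$. The proof of \eqref{eq:L1} now applies without change.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fail}]
Take $m$ districts of $N$ students each, where $N$ is a multiple of $10$, $n=mN$, and $m/\sqrt n\to a$. Each district has two selective colleges, $1$ and $2$, with $\uq=N/10$ seats each, and a college $3$ with $N$ seats. Students find colleges in other districts unacceptable. Tastes are logit, with weight $\theta$ on each local college and $1-\theta$ on the outside option. Let $\Theta=[1/3,2/3]$ and $\theta_0=1/2$. Scores are uniform on $[0,1]$, independent of each other and of tastes, and thresholds are zero.

For $c=1,2$ and $\delta_c\in[0,1]$, put $y_c=(1-\delta_c)\theta/(1+2\theta)$, and put $g=(1+2\theta)/(1+\theta)$. Direct calculation gives
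\begin{gather*}
\sigma_1=g\,y_1(1-y_2),\qquad\sigma_2=g\,y_2(1-y_1),\\
\sigma_3=\theta(1-\sigma_1-\sigma_2),\qquad\sigma_0=(1-\theta)(1-\sigma_1-\sigma_2).
\end{gather*}
The map $(y_1,y_2)\mapsto(\sigma_1,\sigma_2)$ has Jacobian determinant $g^2(1-y_1-y_2)>0$. It is injective, because $\sigma_1-\sigma_2$ determines $y_1-y_2$, and $\sigma_1$ increases in $y_1$ when that difference is fixed. For every $\theta$, the market clears in expectation at the interior point $y_1=y_2=y(\theta)$ with $y(1-y)=1/(10g)$. By compactness, the range of the map contains a closed ball $U$ around $(1/10,1/10)$ that does not depend on $\theta$.

Assumptions~\ref{a:eq}--\ref{a:jac} follow from these formulas, with $\bF$ the set of selective colleges and $\rho=\mathbf1$. Within a district, $(\theta,\sigma_1,\sigma_2)$ is a nonsingular reparametrization of $(\theta,\delta_1,\delta_2)$. This gives Assumption~\ref{a:id}(i) and $\I_n^*=(4/5)/(\theta_0(1-\theta_0))=16/5$. Part (ii) is immediate. Part (iii) holds because $|\sigma_3-\sigma_0|\ge\frac37|2\theta-1|$ at all cutoffs.

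With probability tending to one, all selective colleges fill. Consider a district with $N_3$ students at college $3$ and $N_0$ unmatched. Changing variables to $(\sigma_1,\sigma_2)$ in \eqref{eq:exact} gives
\[
L^{\bullet}=\theta^{N_3}(1-\theta)^{N_0}\,\uq^2\int(\sigma_1\sigma_2)^{\uq-1}(1-\sigma_1-\sigma_2)^{N-2\uq}\,H^\bullet\,d\sigma_1d\sigma_2 ,
\]
where the integral is over the range of the map, $H^{\stu}=1$, and
\[
H^{\stab}=\frac{(1-y_1)(1-y_2)}{1-y_1-y_2}.
\]
The function $H^{\stab}$ is bounded, and it is smooth in $(\theta,\sigma_1,\sigma_2)$ on $\Theta\times U$. The rest of the integrand is proportional to a Dirichlet density that concentrates at $(1/10,1/10)$ and gives exponentially small mass, in $N$, to the complement of $U$. Let $G_N(\theta)$ be the Dirichlet expectation of $H^{\stab}1_U$. Multiplying over districts, we find that, uniformly in $\theta$ and up to factors $1+o(1)$, $L^{\stu}$ is proportional to a binomial likelihood with $4n/5$ trials, and $L^{\stab}/L^{\stu}=G_N(\theta)^m$.

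Now $G_N$ and its derivative converge uniformly to $G(\theta)=1+y(\theta)^2/(1-2y(\theta))$ and its derivative. Since $g'>0$, we have $y'<0$, and so $\beta=-(\log G)'(\theta_0)>0$. Thus $m\log\big(G_N(\theta_h)/G_N(\theta_0)\big)$ converges to $-a\beta h$ and is $O(|h|)$ uniformly. The binomial log likelihood ratio is uniformly strongly concave in $h$, and it equals $h\Delta_n-\I^*h^2/2+o_p(1)$ by Theorem~\ref{thm:main}(i). Concavity makes this expansion uniform on bounded sets and supplies a Gaussian envelope. Dominated convergence gives the stated posterior.
\end{proof}

\end{document}
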